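# A Wasserstein threshold for uniqueness in nonlocal Isaacs equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonlocal Isaacs equations describe games in which two players control the Lévy measure of a jump process. It is an open problem whether their viscosity solutions obey a comparison principle when the Lévy measures are uniformly comparable to a stable one and depend continuously on the position. We show that the answer is negative, and we locate the regularity at which it changes. Let $\sigma\in(1,2)$ be the order of the equation and $\theta$ the Hölder exponent of its kernels. Then: (i) comparison holds if $\theta>1-1/\sigma$; (ii) in every dimension $n$, a Dirichlet problem can have a continuum of $C^1$ solutions if $\theta<\min\{1-1/\sigma,\,n/(2n+4)\}$; (iii) consequently $1-1/\sigma$ is the exact threshold whenever $n\ge 4(\sigma-1)/(2-\sigma)$. The threshold comes from a transport problem between Lévy measures in which the origin absorbs and releases mass. The counterexample has symmetric kernels and no lower order terms.

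*Keywords:* Comparison principle | Isaacs equation | Lévy measure | Viscosity solution | Wasserstein distance.

## 1 Introduction

The value of a game driven by jumps is expected to solve an integro-differential equation of Isaacs type. Such solutions need not be classical, so the equation identifies the value only if its viscosity solutions are unique. Uniqueness is known for translation invariant equations (Caffarelli and Silvestre, 2009), and for equations in Lévy–Itô form, where the jumps are Lipschitz functions of the position (Jakobsen and Karlsen, 2006; Barles and Imbert, 2008).

Another natural class consists of Lévy measures $k(x,z)|z|^{-n-\sigma}\,dz$, with $k$ bounded above and below and continuous in $x$. Solutions exist in this class (Mou, 2017), and they are classical for concave equations with Hölder kernels (Serra, 2015). Whether comparison holds in general is one of the open problems listed in the Nonlocal Equations Wiki, where a positive answer is expected. We disprove it for every order $\sigma\in(1,2)$ and in every dimension.

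Our starting point is the method that Catalano, Lavenant, Lijoi and Prünster (2021) developed to measure dependence between random measures. They compare two intractable laws through their Lévy measures, using the extended Wasserstein distance of Figalli and Gigli (2010). They reduce the transport to one dimension, where it is solved by matching tail integrals, and they obtain bounds from Kantorovich potentials that vanish at the origin. We proceed in three steps.

1. We view the increments of a subsolution and a supersolution as such a pair of potentials. Short jumps are coupled by matching tail integrals along rays, and unmatched long jumps are sent to the origin. The cost vanishes in the limit when $\theta>1-1/\sigma$.
2. Below that exponent, we construct a family of self-similar functions that oscillate too much to be touched by test functions on a Cantor set.
3. We build one Isaacs operator that annihilates the whole family away from this set.

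The closest earlier results are the following. Mou and Święch (2015) prove comparison when one of the two functions is known to be regular. They compare the kernels in total variation, which for Lipschitz solutions leads to the condition $\theta>\sigma-1$. Guillen, Mou and Święch (2019) introduced extended couplings into the doubling of variables, and proved comparison for Lévy measures that are Lipschitz in an extended Wasserstein distance. The reading of increments as potentials is theirs. Our positive result needs no regularity of the two functions, and its exponent $(\sigma-1)/\sigma$ is smaller than $\sigma-1$.

We also use the concave penalization of Ishii and Lions (1990), in the nonlocal form of Barles, Chasseigne and Imbert (2011). The strategy of constructing a function first and an equation afterwards is taken from Nadirashvili and Vlăduţ (2008), who used it to produce singular solutions of second order equations. Nadirashvili (1997) found non-uniqueness for second order equations with measurable coefficients. We know of no earlier example, in the class considered here, with continuous kernels.

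Section 2 states the main result. Section 3 describes the coupling behind its positive part. Sections 4 and 5 construct the solutions and the operator of the counterexample. All proofs are in the Supplementary Material that follows.

## 2 Main result

Fix $n\ge1$ and $\sigma\in(1,2)$. Let $m(dz)=|z|^{-n-\sigma}dz$, and let $\|\cdot\|$ be the norm of $L^1(m)$. For a measurable kernel $k$, set
$$
L_ku(x)=\int\big(u(x+z)-u(x)-\nabla u(x)\cdot z\big)\,k(x,z)\,m(dz).
$$
If $k$ is even in $z$, then $L_ku(x)=\frac12\int \Delta_xu(z)\,k(x,z)\,m(dz)$, where
$$
\Delta_xu(z)=u(x+z)+u(x-z)-2u(x).
$$

**Definition 1.** An *Isaacs operator of class* $\theta\in(0,1]$ has the form
$$
Iu=\sup_\alpha\inf_{\alpha'}\big(L_{k_{\alpha\alpha'}}u+F_{\alpha\alpha'}\big).
$$
The functions $F_{\alpha\alpha'}$ have a common bound and a common modulus of continuity. For some $\Lambda<\infty$, every kernel satisfies
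$$
1\le k(x,z)\le\Lambda,\qquad |k(x,z)-k(y,z)|\le\Lambda|x-y|^\theta .
$$
The operator is *pure* if all kernels are even in $z$ and all $F_{\alpha\alpha'}$ vanish.

We use the usual notion of viscosity solution. Let $u$ be bounded and upper semicontinuous on $\mathbb R^n$. It is a subsolution in an open set $\Omega$ if the following holds: whenever a $C^2$ function $\varphi$ touches $u$ from above at $x\in\Omega$ in a ball centred at $x$, the function $\tilde\varphi$ equal to $\varphi$ in that ball and to $u$ elsewhere satisfies $I\tilde\varphi(x)\ge0$. Supersolutions are defined symmetrically, and a solution is both.

**Theorem 1.** *Let $n\ge1$ and $1<\sigma<2$.*

*(i) Let $I$ be an Isaacs operator of class $\theta>1-1/\sigma$. Let $u$ be a subsolution and $v$ a supersolution in a bounded open set $\Omega$. If $u\le g\le v$ outside $\Omega$ for some bounded uniformly continuous $g$, then $u\le v$.*

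*(ii) Let $0<\theta<\min\{1-1/\sigma,\ n/(2n+4)\}$. There are a pure Isaacs operator $I$ of class $\theta$ and a function $g\in C_c^1(\mathbb R^n)$ such that the problem*
$$
Iu=0\ \text{ in }B_1,\qquad u=g\ \text{ outside }B_1
$$
*has a continuum of viscosity solutions in $C_c^1(\mathbb R^n)$.*

*Remark 1.* The two ranges meet when $n\ge4(\sigma-1)/(2-\sigma)$. This includes all dimensions if $\sigma\le6/5$. For no $\sigma$ can the exponent in (i) be lowered independently of the dimension.

*Remark 2.* We do not decide the borderline $\theta=1-1/\sigma$, nor the gap between the two ranges in lower dimensions. The constant $\Lambda$ in (ii) is large. The construction depends on jumps and makes no claim about second order equations.

## 3 Couplings between Lévy measures

Lévy measures have infinite mass near the origin, and their tails may have different masses. Both features are accommodated by allowing mass to be exchanged with the origin.

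**Definition 2.** An *extended coupling* of two measures $\nu^1,\nu^2$ on $\mathbb R^n\setminus\{0\}$ is a measure $\pi$ on $\mathbb R^{2n}\setminus\{0\}$ whose marginals, restricted to $\mathbb R^n\setminus\{0\}$, are $\nu^1$ and $\nu^2$.

Suppose that $\xi^i\in L^1(\nu^i)$ vanish at the origin and satisfy $\xi^1(z)-\xi^2(z')\le\Theta(z-z')$ for a cost $\Theta$. Integration against any extended coupling gives
$$
\int\xi^1\,d\nu^1-\int\xi^2\,d\nu^2\le\int\Theta(z-z')\,d\pi(z,z'). \tag{1}
$$
The cost we need is the Taylor remainder of a penalization. Assume $\theta>1-1/\sigma$, and choose $\kappa$ with $\sigma(1-\theta)<\kappa<1$. For $\delta>0$ and $d\in\mathbb R^n$, let
$$
\Phi(d)=(|d|^2+\delta^2)^{\kappa/2},\qquad \Theta(w)=\Phi(d+w)-\Phi(d)-\nabla\Phi(d)\cdot w .
$$

**Proposition 2.** *There are $h_0>0$ and $C_0\ge1$, depending only on $n,\sigma,\theta,\kappa,\Lambda$, with the following property. Let $h=|d|\le h_0$ and $r=(h^2+\delta^2)^{1/2}$. If $1\le k_1,k_2\le\Lambda$ and $|k_1-k_2|\le\Lambda h^\theta$, then $k_1m$ and $k_2m$ have an extended coupling $\pi$ with*
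$$
\int\Theta(z-z')\,d\pi\le C_0\,r^{\kappa-\sigma(1-\theta)}-C_0^{-1}h^{\kappa-\sigma}\,\mathbf 1_{\{h\ge C_0\delta\}}.
$$

The exponent has a simple origin. Take $\kappa$ close to $1$ and $r$ comparable to $h$. Rearranging the jumps shorter than $\rho$ costs about $h^{2\theta-1}\rho^{2-\sigma}$. Sending the unmatched longer jumps to the origin costs about $h^\theta\rho^{1-\sigma}$. At $\rho=h^{1-\theta}$ both costs equal $h^{1-\sigma(1-\theta)}$.

## 4 Construction of the solutions

Let $\theta$ be as in Theorem 1(ii), and put $\tau=\theta/(1-\theta)$. Then $\tau<\min\{\sigma-1,\ n/(n+4)\}$. We can therefore choose $\beta>1$ so close to $1$ that
$$
\gamma:=\beta+\tau<\sigma,\qquad 2\tau/n<1-\gamma/2. \tag{2}
$$
The construction takes place in $P=B_{60}$ and depends on a small ratio $\varepsilon$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\varepsilon\to0$. The symbols $\lesssim$ and $\asymp$ allow constants that depend on $\varepsilon$, but not on points, generations or coefficients. All cutoff functions are smooth, take values in $[0,1]$ and do not depend on $\varepsilon$. There are three ingredients.

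*Summits.* Let $(o_1,o_2,o_3,o_4)=(0,10e_1,30e_1,50e_1)$, with signs $\varsigma_1=\varsigma_2=1$ and $\varsigma_3=\varsigma_4=-1$. Take a cutoff $\chi_1$ supported in $B_1$ and equal to $1$ on $\overline B_{1/2}$. Set
$$
W=\sum_{i=1}^4\varsigma_i\,\chi_1(\cdot-o_i).
$$

*Probes.* Fix an integer $M>1/(\beta-\tau)$. Let $\mathcal G$ consist of the functions
$$
\pm1,\qquad \pm\cos\big(\varepsilon^{-l/M}x_i/120\big),\qquad \pm\sin\big(\varepsilon^{-l/M}x_i/120\big)\qquad(0\le l\le M,\ 1\le i\le n).
$$
Assign to them the points $z_g=1000e_1,2000e_1,\dots$, and let $R=1000(|\mathcal G|+1)$. Take a cutoff $\chi_2$ supported in $B_{200}$ and equal to $1$ on $B_{100}$. Set
$$
\Gamma=\sum_{g\in\mathcal G}(\chi_2g)(\cdot-z_g).
$$

*Pedestals.* Take a cutoff $\chi$ supported in $B_{4R}$ and equal to $1$ on $B_{3R}$. Small copies of $\chi$ will be placed at the centres given by the next lemma.

**Lemma 3.** *For small $\varepsilon$ there are a finite set $\mathcal C\subset\bigcup_iB_2(o_i)$, with mutual distances at least $16R\varepsilon$, and levels $\lambda_c\in[-4,4]$ for $c\in\mathcal C$, with the following property. For every $x\in\bigcup_iB_{3/2}(o_i)$ and $\lambda\in[-4,4]$ there are $c,c'\in\mathcal C$ such that*
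$$
|c+c'-2x|\le\varepsilon,\qquad |c-x|+|c'-x|=o(\varepsilon^{\gamma/2}),\qquad \lambda_c=\lambda_{c'},\qquad|\lambda_c-\lambda|\le\varepsilon^\tau/2,
$$
*uniformly in $x$ and $\lambda$.*

Write $\varsigma_c=\varsigma_i$ for $c\in B_2(o_i)$, and $f_c(x)=f((x-c)/\varepsilon)$ for any function $f$. We define $U$ and $V$ by
$$
\begin{aligned}
U&=\Gamma+\sum_{c\in\mathcal C}\Big(-\varepsilon^{\beta-\tau}\varsigma_c\lambda_c\,\chi_c+\varepsilon^\beta U_c\Big),\\
V&=W+\sum_{c\in\mathcal C}\Big(-\tfrac12\varepsilon^{\beta-\tau}\varsigma_c\lambda_c^2\,\chi_c+\varepsilon^\beta\lambda_cU_c+\varepsilon^\gamma V_c\Big).
\end{aligned} \tag{3}
$$
The summands have disjoint supports. Hence (3) is a contraction on pairs of continuous functions supported in $\overline B_R$, and it has a unique solution. The function $V$ vanishes outside $P$ and $V(0)=1+o(1)$. Our solutions will be
$$
u_b=U+bV,\qquad 0\le b\le1/16 .
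$$

A *cell of generation* $j$ is the image of $P$ under a composition of $j$ maps $x\mapsto c+\varepsilon x$. The points that belong to cells of all generations form a compact set $S\subset P$. For $x\in P\setminus S$, let $N(x)$ be the last generation with a cell containing $x$, and let $\ell(x)=\varepsilon^{N(x)}$.

Suppose that $x$ lies in the cell indexed by $c_1,\dots,c_j$, and let $p_j\in P$ be its preimage. For $f=aU+bV$, iteration of (3) gives
$$
f(x+\varepsilon^jy)=(a_jU+b_jV+E_j)(p_j+y)\qquad\text{whenever }p_j+y\in B_{3R}, \tag{4}
$$
where
$$
a_j=\varepsilon^{j\beta}(a+b\bar\lambda_j),\qquad b_j=\varepsilon^{j\gamma}b,\qquad\bar\lambda_j=\sum_{i=0}^{j-1}\varepsilon^{i\tau}\lambda_{c_{i+1}}\in[-8,8].
$$
The function $E_j$ collects constants and coarser copies of $W$. It satisfies $|D^2E_j|\le o(1)|b_j|$ uniformly in $j$.

We call a family of functions $\xi\in L^1(m)$ *balanced* if $\|\xi\|\lesssim\min\{\|\xi_+\|,\|\xi_-\|\}$ throughout the family. Each member is then annihilated by a kernel with uniform upper and lower bounds. The next statements hold for all sufficiently small $\varepsilon$.

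**Proposition 4.** *Let $x\in P\setminus S$, $f=aU+bV$, $N=N(x)$ and $\ell=\ell(x)$. Then*
$$
\|\Delta_xf\|\asymp\big\|(\Delta_xf)_\pm\mathbf 1_{B_{2R\ell}}\big\|\asymp(|a_N|+|b_N|)\,\ell^{-\sigma}.
$$
*In particular, these second differences are balanced. Moreover, no $C^2$ function touches any $u_b$, from above or from below, at a point of $S$.*

The pedestals are essential here. For a combination $aU+bV$ in which $V$ dominates, their heights form a parabola in the level $\lambda_c$. Its vertex is at the level where the next copy of $U$ cancels. This forces the interior extrema of the combination onto $S$.

**Proposition 5.** *The functions $s\Delta_xU-t\Delta_yU$, with $x,y\in P\setminus S$ and $s,t\ge0$, are balanced.*

## 5 Construction of the operator

Let $\alpha=(y_\alpha,b)$ range over $(P\setminus S)\times[0,1/16]$, and set
$$
\xi_\alpha=\Delta_{y_\alpha}u_b\big/\|\Delta_{y_\alpha}u_b\| .
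$$
Let $\mathcal K$ be the set of even measurable functions of $z$ with values in $[1,\Lambda]$. Write $\langle k,\xi\rangle=\int k\xi\,dm$.

**Proposition 6.** *There are constants $\Lambda$ and $C_1$ such that:*

*(a) for every $\alpha$, some $k_\alpha^+\in\mathcal K$ satisfies $\langle k_\alpha^+,\xi_\alpha\rangle\ge1$;*

*(b) for all $\alpha,\tilde\alpha$, some $k\in\mathcal K$ satisfies $\langle k,\xi_\alpha\rangle\le0$ and $\langle k,\xi_{\tilde\alpha}\rangle\ge-C_1|y_\alpha-y_{\tilde\alpha}|^\theta$.*

For an index $\alpha$ and $k\in\mathcal K$, define
$$
k_{\alpha k}(x,\cdot)=(1-t)\,k+t\,k_\alpha^+,
$$
where $t=t_{\alpha k}(x)$ is the least number in $[0,1]$ for which
$$
\langle k_{\alpha k}(x,\cdot),\xi_\alpha\rangle\ge-C_1|x-y_\alpha|^\theta. \tag{5}
$$
The operator of Theorem 1(ii) is, up to a dilation,
$$
Iu=\sup_\alpha\,\inf_{k\in\mathcal K}L_{k_{\alpha k}}u. \tag{6}
$$

---

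# Supplementary Material

We first collect two preliminary facts. We then prove the results of Sections 3, 4 and 5, and finally Theorem 1.

## SM1 Preliminaries

The first lemma is a version of Lemma 3.3 of Caffarelli and Silvestre (2009).

**Lemma SM1.** *Let $Iu\ge\eta$ in the viscosity sense, and let a $C^2$ function $\varphi$ touch $u$ from above at $x$. Then $\xi(z)=u(x+z)-u(x)-\nabla\varphi(x)\cdot z$ belongs to $L^1(m)$, and*
$$
\sup_\alpha\inf_{\alpha'}\Big(\int\xi\,k_{\alpha\alpha'}(x,\cdot)\,dm+F_{\alpha\alpha'}(x)\Big)\ge\eta .
$$
*The symmetric statement holds for supersolutions.*

*Proof.* Let $\xi_\rho$ be defined like $\xi$, with $\varphi$ in place of $u$ for $|z|<\rho$. The inequality holds for $\xi_\rho$ by definition. The norms $\|(\xi_\rho)_+\|$ are bounded as $\rho\to0$. Since $1\le k\le\Lambda$, the inequality bounds $\|(\xi_\rho)_-\|$ as well. Fatou's lemma gives $\xi\in L^1(m)$. Hence $\|\xi_\rho-\xi\|\to0$, and we can pass to the limit uniformly in the indices. ∎

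**Lemma SM2.** *For small $\varepsilon$, the functions of Section 4 have the following properties.*

*(a) We have $|U|\le1$ everywhere. On $B_{800}$, both $U$ and $V-W$ are $O(\varepsilon^{\beta-\tau})$. The Lipschitz constant of $U$ on $P$ is $o(1/\varepsilon)$.*

*(b) The functions $U,V$ belong to $C^{1,\beta-1}(\mathbb R^n)$.*

*(c) Let $x\in P\setminus S$, $\ell=\ell(x)$, and let $f$ be $V$ or any $u_b$. Then $f$ is smooth on $B_{\varepsilon\ell}(x)$, with $|D^if|\lesssim\ell^{\beta-i}$ there for $i=2,3$. Moreover,*
$$
\|\Delta_xf-\Delta_yf\|\lesssim|x-y|\,\ell^{\beta-1-\sigma}\qquad\text{if }|x-y|\le\varepsilon\ell/2. \tag{SM1}
$$

*Proof.* The bounds on the values in (a) follow directly from (3), because $\Gamma$ vanishes on $B_{800}$.

Iterating (3), write $f=\sum_{j\ge0}f^{(j)}$. The term $f^{(j)}$ is a sum of smooth profiles at scale $\varepsilon^j$, with disjoint supports and with coefficients $O(\varepsilon^{j\beta})$. Thus $|D^if^{(j)}|\lesssim\varepsilon^{j(\beta-i)}$ for $i\le3$, which gives (b).

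The profile of $U$ has Lipschitz constant $O(1/\varepsilon)$, and so does $U$, since $\beta>1$. On $P$ the probes vanish. There (3) gives the Lipschitz constant $O(\varepsilon^{\beta-\tau-1}+\varepsilon^{\beta-2})=o(1/\varepsilon)$.

For (c), let $N=N(x)$. The terms with $j\ge N+2$ are supported in the copies of $B_{53}$ of generation $N+1$. The point $x$ lies outside the corresponding copies of $B_{60}$. These terms therefore vanish on $B_{\varepsilon\ell}(x)$, and the derivative bounds follow.

Finally, $|\Delta_xf(z)-\Delta_yf(z)|\lesssim|x-y|\,|z|^2\ell^{\beta-3}$ for $|z|<\varepsilon\ell/2$. By (b), the same difference is $\lesssim|x-y|\,|z|^{\beta-1}$ for all $z$. Integration gives (SM1). ∎

## SM2 Proofs of Section 3: Couplings between Lévy measures

*Proof of Proposition 2.* In this proof, $C$ depends only on $n,\sigma,\theta,\kappa,\Lambda$. We have
$$
|\Theta(w)|\le C\min\{r^{\kappa-2}|w|^2,\ r^{\kappa-1}|w|\}. \tag{SM2}
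$$
For $|w|\le r/2$ this is Taylor's formula. For $|w|>r/2$ it follows from $|\Phi(d+w)-\Phi(d)|\le|w|^\kappa$ and $|\nabla\Phi(d)|\le r^{\kappa-1}$.

Write $k_i=\frac12+k_i'$ and put $\rho=r^{1-\theta}$. We build $\pi$ as a sum of three couplings.

*Short jumps.* For a unit vector $e$ and $0<t\le\rho$, consider the tail integrals
$$
G_i(t)=\int_t^\rho k_i'(se)\,s^{-1-\sigma}\,ds .
$$
Each is a decreasing bijection onto $[0,\infty)$. The map $te\mapsto t'e$, with $t'=G_2^{-1}(G_1(t))$, therefore sends $k_1'm|_{B_\rho}$ to $k_2'm|_{B_\rho}$. Since $k_2'\ge\frac12$,
$$
\frac{|t'^{-\sigma}-t^{-\sigma}|}{2\sigma}\le|G_2(t')-G_2(t)|=|G_1(t)-G_2(t)|\le\frac{\Lambda h^\theta t^{-\sigma}}{\sigma}.
$$
For small $h_0$ this yields $|t'-t|\le Ch^\theta t$. By (SM2), the cost is at most
$$
Cr^{\kappa-2}h^{2\theta}\rho^{2-\sigma}\le Cr^{\kappa-\sigma(1-\theta)}.
$$

*Long jumps.* For $|z|>\rho$, place $\min\{k_1',k_2'\}m$ on the pairs $(z,z)$. Place $(k_1'-k_2')_+m$ on the pairs $(z,0)$, and $(k_2'-k_1')_+m$ on the pairs $(0,z)$. By (SM2), the cost is at most
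$$
Cr^{\kappa-1}h^\theta\rho^{1-\sigma}\le Cr^{\kappa-\sigma(1-\theta)}.
$$

*The common part $m/2$.* The radial second derivative of $|d|^\kappa$ is $\kappa(\kappa-1)h^{\kappa-2}<0$. By continuity and homogeneity, there is $c_0>0$ such that, if $\delta\le c_0h$, then
$$
\Theta(z)\le-c_0h^{\kappa-2}|z|^2\quad\text{on}\quad A=\{|z|\le c_0h,\ |z\cdot d|\ge(1-c_0)|z|h\}.
$$
The set $A$ is symmetric. If $\delta\le c_0h$, place $m|_A/2$ on the pairs $(z,0)$, place another copy on the pairs $(0,z)$, and place the rest of $m/2$ on the diagonal. The cost is at most $-C^{-1}h^{\kappa-\sigma}$. If $\delta>c_0h$, place all of $m/2$ on the diagonal, at no cost. ∎

## SM3 Proofs of Section 4: Construction of the solutions

*Proof of Lemma 3.* By (2), we can choose $\omega$ with $2\tau/n<\omega<1-\gamma/2$. Put $T=\lceil\varepsilon^{-\omega}\rceil$ and $\varrho=32R\varepsilon$.

Take an $\varepsilon/2$-net of $[-\varrho/4,\varrho/4]^n$ with $O(1)$ points, and an $\varepsilon^\tau/2$-net of $[-4,4]$ with $O(\varepsilon^{-\tau})$ points. A *label* is a pair formed by one point of each net. There are $Q=O(\varepsilon^{-\tau})$ labels.

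Give independent uniform labels to the sites $i\in(\mathbb Z/T\mathbb Z)^n$. For a fixed $j$, the involution $i\mapsto j-i$ has at most $2^n$ fixed points. The probability that no pair $\{i,j-i\}$ carries a prescribed label at both sites is thus at most
$$
(1-Q^{-2})^{(T^n-2^n)/2}.
$$
Since $n\omega>2\tau$, the sum over all $QT^n$ choices of $j$ and of the label tends to zero. Fix a labelling for which all these pairs exist, and extend it periodically to $\mathbb Z^n$.

A site $i$ with label $(y,\lambda)$ gives the centre $\varrho i+y$, with level $\lambda$. Let $\mathcal C$ consist of the centres in $\bigcup_iB_2(o_i)$. Their mutual distances are at least $\varrho/2$.

Given $x$, choose $j\in\mathbb Z^n$ and a net point $y$ with $|2x-\varrho j-2y|\le\varepsilon$. Choose $i$ such that $i$ and $j-i$ both have offset $y$ and a net level nearest to the prescribed $\lambda$. By periodicity we may assume $|i-j/2|_\infty\le T$. The two centres are then at distance $O(T\varepsilon)=o(\varepsilon^{\gamma/2})$ from $x$. ∎

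The following pointwise statement is the core of Proposition 4.

**Lemma SM3.** *Let $\varepsilon$ be small and let $f=aU+bV+E$ on $B_{3R}$, where $|D^2E|\le o(1)|b|$. Let $p\in P$. Suppose that $|a|\ge4|b|$, or that $p$ lies in no cell of generation $1$. Then there is $z$ with $|z|\le R$ and*
$$
\Delta_pf(z)\gtrsim|a|+|b| .
$$

*Proof.* We may assume $(a,b)\ne(0,0)$, and we use Lemma SM2(a) throughout.

*Case 1: $|a|\ge4|b|$.* Take $z=z_g$ for the constant probe $g=\operatorname{sign}a$. Then $U(p+z)=g$, while $U(p-z)=V(p\pm z)=0$. Hence
$$
\Delta_pf(z)\ge|a|-2|b|-o(|a|)\ge|a|/4 .
$$

In the remaining cases $|a|<4|b|$, and we normalize $|b|=1$. Call the two summits with $\varsigma_i=b$ *favourable*.

*Case 2: $p$ lies in neither unit ball around a favourable summit.* Then $bW(p)\le0$. The two positive summits are at distance $10$, and the two negative ones at distance $20$. Hence, for at least one favourable summit $o$, the point $2p-o$ lies in neither unit ball around an unfavourable summit. For $z=o-p$ we obtain $b\Delta_pW(z)\ge1$. The points $p$ and $p\pm z$ lie in $B_{800}$, so $\Delta_pf(z)\ge1-o(1)$.

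*Case 3: $p\in B_1(o_i)$ with $\varsigma_i=b$.* Put
$$
H=\tfrac12\varepsilon^{\beta-\tau}a^2\ge0,\qquad\rho_c=\varepsilon^{-\tau}(a+b\lambda_c).
$$
Completing the square in (3), and using $\gamma=\beta+\tau$, we find on $B_3(o_i)$
$$
\tilde f:=aU+bV-bW=\sum_c\Big(\big(H-\tfrac12\varepsilon^\gamma\rho_c^2\big)\chi_c+\varepsilon^\gamma(\rho_cU_c+bV_c)\Big).
$$

We first bound $\tilde f(p)$ from above. If $p$ lies in no ball $B_{3R\varepsilon}(c)$, then only a pedestal can contribute, and $\tilde f(p)\le H$. If $p$ lies in such a ball, then $\chi_c(p)=1$. Also $V_c(p)=0$, because $p\notin c+\varepsilon P$. Since $|U|\le1$, in both situations
$$
\tilde f(p)\le H+\varepsilon^\gamma\max_{\rho\in\mathbb R}\big(|\rho|-\tfrac12\rho^2\big)=H+\tfrac12\varepsilon^\gamma. \tag{SM3}
$$

Now apply Lemma 3 with $x=p-\varepsilon o_i$ and $\lambda=-a/b$, and take $z=(c-c')/2$. Then $|z|^2=o(\varepsilon^\gamma)$ and $|\rho_c|=|\rho_{c'}|\le\frac12$. Moreover,
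$$
p+z=c+\varepsilon q,\qquad p-z=c'+\varepsilon q,\qquad\text{with }|q-o_i|\le\tfrac12 .
$$
At $q$ we have $bV=1+o(1)$ and $U=o(1)$. Therefore
$$
\tilde f(p\pm z)\ge H+\big(\tfrac78-o(1)\big)\varepsilon^\gamma .
$$
The second differences of $W$ and $E$ are $O(|z|^2)=o(\varepsilon^\gamma)$. Together with (SM3), this gives $\Delta_pf(z)\ge(\frac34-o(1))\varepsilon^\gamma$. ∎

*Proof of Proposition 4.* Write $\mu_j=|a_j|+|b_j|$.

For the lower bounds, use (4) at generation $N$. The point $p_N$ lies in no cell of generation $1$, so Lemma SM3 applies to $f$ and to $-f$. In the rescaled variable, the second difference is Lipschitz with constant $\lesssim\mu_N$. Each sign thus persists, with size $\gtrsim\mu_N$, on a ball of radius $\gtrsim1$ inside $B_{2R}$. Scaling back gives
$$
\|(\Delta_xf)_\pm\mathbf 1_{B_{2R\ell}}\|\gtrsim\mu_N\ell^{-\sigma}.
$$

For the upper bound, (4) and Lemma SM2(c) at the point $p_N$ give
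$$
|\Delta_xf(z)|\lesssim
\begin{cases}
\mu_N|z|^2/\ell^2,&|z|\le R\ell,\\
\mu_j,&R\varepsilon^{j+1}<|z|\le R\varepsilon^j,\quad j<N,\\
\mu_0,&|z|>R .
\end{cases}
$$
Hence $\|\Delta_xf\|\lesssim\sum_{j\le N}\mu_j\varepsilon^{-j\sigma}$. The recursions $a_{j+1}=\varepsilon^\beta(a_j+\lambda_{c_{j+1}}b_j)$ and $b_{j+1}=\varepsilon^\gamma b_j$ imply $\mu_j\le5\varepsilon^{-\gamma}\mu_{j+1}$. For small $\varepsilon$ we have $5\varepsilon^{\sigma-\gamma}\le\frac12$, so the sum is at most twice its last term.

Finally, let $x\in S$ and $f=u_b$. For every $j$ we have $a_j\ge\varepsilon^{j\beta}/2\ge4|b_j|$. By Lemma SM3, the function $\Delta_xf$ takes values of both signs and of size $\gtrsim\varepsilon^{j\beta}$ in $\overline B_{R\varepsilon^j}$. A touching $C^2$ function would give a one-sided bound by a multiple of $|z|^2$. This is impossible because $\beta<2$. ∎

*Proof of Proposition 5.* *Step 1: the probes separate points.* For $p,p'\in P$, let $\mathfrak e=\max_{g\in\mathcal G}|g(p)-g(p')|$. Choose a coordinate in which $p$ and $p'$ differ most. Then choose the largest of the probe frequencies whose product with this difference is at most $1$. The corresponding sine and cosine show that
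$$
\min\{|p-p'|/\varepsilon,\ \varepsilon^{1/M}\}=O(\mathfrak e).
$$
Since $1/M<\beta-\tau$, Lemma SM2(a) gives $|U(p)-U(p')|=o(\mathfrak e)$.

Let $H=\max_{g\in\mathcal G}(sg(p)-tg(p'))$. The family $\mathcal G$ is symmetric and contains $\pm1$, so
$$
H\ge|s-t|,\qquad H\ge\max\{s,t\}\,\mathfrak e-|s-t| .
$$
It follows that $|sU(p)-tU(p')|=o(H)$, and that
$$
H\gtrsim D(p,p'):=|s-t|+\max\{s,t\}\,|p-p'| .
$$

For $|y|\le1$ we have $U(p+z_g+y)=g(p+y)$ and $U(p-z_g-y)=0$. Thus, for a maximizing $g$, the function $s\Delta_pU-t\Delta_{p'}U$ equals $H+o(H)$ at $z_g$ and $-H+o(H)$ at $z_{-g}$. Near these points its gradient is $\lesssim D(p,p')$. Consequently,
$$
\big\|(s\Delta_pU-t\Delta_{p'}U)_\pm\mathbf 1_{\{999\le|z|\le R\}}\big\|\gtrsim D(p,p'). \tag{SM4}
$$

Now let $\xi=s\Delta_xU-t\Delta_yU$. By symmetry, assume $N(x)\ge N(y)$. We distinguish two situations by means of a large integer $J$.

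*Step 2: $N(x)>N(y)+J$.* Put $X=s\,\ell(x)^{\beta-\sigma}$ and $Y=t\,\ell(y)^{\beta-\sigma}$. Proposition 4 gives $\|\xi\|\lesssim X+Y$. By Lemma SM2(c), for $J\ge2$,
$$
t\,\|\Delta_yU\,\mathbf 1_{B_{2R\ell(x)}}\|\lesssim\varepsilon^{J(2-\sigma)}Y .
$$
Using Proposition 4 first at $x$ and then at $y$, we obtain
$$
\|\xi_\pm\|\ge C^{-1}X-C\varepsilon^{J(2-\sigma)}Y,\qquad\|\xi_\pm\|\ge C^{-1}Y-CX,
$$
with $C$ independent of $J$. Multiply the first inequality by $2C^2$ and add the second. For a sufficiently large $J$, which we now fix, this gives $\|\xi_\pm\|\gtrsim X+Y$.

*Step 3: $N(x)\le N(y)+J$.* Let $N=N(y)$. For $j\le N$, let $p_j,p_j'\in P$ be the preimages of $x,y$ in their cells of generation $j$, and put $D_j=D(p_j,p_j')$. For $f=U$, the function $E_j$ in (4) is constant. Hence
$$
\xi(\varepsilon^jz)=\varepsilon^{j\beta}\big(s\Delta_{p_j}U-t\Delta_{p_j'}U\big)(z),\qquad|z|\le R .
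$$
The annuli in (SM4), rescaled by $\varepsilon^j$, are disjoint. Therefore
$$
\|\xi_\pm\|\gtrsim\sum_{j\le N}\varepsilon^{j(\beta-\sigma)}D_j .
$$

We bound $\|\xi\|$ by the same sum. Since $U$ is bounded and Lipschitz, the region $R\varepsilon^{j+1}<|z|\le R\varepsilon^j$ contributes $\lesssim\varepsilon^{j(\beta-\sigma)}D_j$. Likewise, the region $|z|>R$ contributes $\lesssim D_0$.

For the remaining region $|z|\le R\varepsilon^N$, observe that $N(p_N),N(p_N')\le J$. It follows that
$$
\|s\Delta_{p_N}U-t\Delta_{p_N'}U\|\lesssim D_N .
$$
Indeed, this is a consequence of (SM1) and Proposition 4 when $|p_N-p_N'|\le\varepsilon^{J+1}/2$, and of Proposition 4 alone otherwise. This region thus contributes $\lesssim\varepsilon^{N(\beta-\sigma)}D_N$. ∎

## SM4 Proofs of Section 5: Construction of the operator

*Proof of Proposition 6.* Proposition 4 gives a constant $c_1\in(0,1]$ with $\|(\xi_\alpha)_\pm\|\ge c_1$ for all $\alpha$. For (a), take $\Lambda\ge2/c_1$. Let $k_\alpha^+$ equal $\Lambda$ where $\xi_\alpha>0$ and $1$ elsewhere.

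For (b), write $\alpha=(x,b)$, $\tilde\alpha=(y,\tilde b)$ and $h=|x-y|$. We first prove that, for $s,t\ge0$, the function $\xi=s\xi_\alpha-t\xi_{\tilde\alpha}$ has a decomposition
$$
\xi=\xi'+\xi'',\qquad\|\xi'\|\lesssim\|\xi'_-\|,\qquad\|\xi''\|\lesssim h^\theta(s+t). \tag{SM5}
$$
By Proposition 4, $\|\Delta_xu_b\|\asymp\ell(x)^{\beta-\sigma}$, and similarly at $y$. Let $\ell=\max\{\ell(x),\ell(y)\}$, and recall that $\theta=\tau/(1+\tau)$.

*Suppose that $h\ge\varepsilon\ell^{1+\tau}/2$.* Apply Proposition 4 at $x$ to $V-\bar\lambda_NU$, where $N=N(x)$. This combination has $a_N=0$, so
$$
\|\Delta_xu_b-(1+b\bar\lambda_N)\Delta_xU\|\lesssim\ell(x)^{\gamma-\sigma}\lesssim\ell^\tau\|\Delta_xu_b\| .
$$
Here $1+b\bar\lambda_N\ge\frac12$, and the same estimate holds at $y$. Since $\ell^\tau\lesssim h^\theta$, Proposition 5 gives (SM5).

*Suppose that $h<\varepsilon\ell^{1+\tau}/2$.* Then $h/\ell\lesssim h^\theta$. If $\ell=\ell(x)$, then (SM1) gives
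$$
\|\Delta_yu_{\tilde b}-\Delta_xu_{\tilde b}\|\lesssim(h/\ell)\,\ell^{\beta-\sigma}\lesssim h^\theta\|\Delta_yu_{\tilde b}\| .
$$
Up to an admissible error, $\xi$ is therefore the second difference at $x$ of a linear combination of $U$ and $V$. That second difference is balanced by Proposition 4. If $\ell=\ell(y)$, exchange the roles of the two points. This proves (SM5).

Next we show that, for suitable $\Lambda$ and $C_1$,
$$
\min_{k\in\mathcal K}\langle k,s\xi_\alpha-t\xi_{\tilde\alpha}\rangle\le C_1h^\theta\,t\qquad\text{for all }s,t\ge0. \tag{SM6}
$$
The minimum equals $\|\xi_+\|-\Lambda\|\xi_-\|$. If $t\le c_1s/2$, then $\|\xi_-\|\ge c_1s/2$ and $\|\xi_+\|\le2s$. The minimum is then nonpositive for $\Lambda\ge4/c_1$. If $t>c_1s/2$, use (SM5). For large $\Lambda$, some $k\in\mathcal K$ has $\langle k,\xi'\rangle\le0$. For that kernel, $\langle k,\xi\rangle\le\Lambda\|\xi''\|\lesssim\Lambda h^\theta t$.

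Finally, the set
$$
\big\{(\langle k,\xi_\alpha\rangle,\langle k,\xi_{\tilde\alpha}\rangle):k\in\mathcal K\big\}\subset\mathbb R^2
$$
is convex, and it is compact because $\mathcal K$ is weak* compact. Suppose that it misses the quadrant $\{X\le0,\ Y\ge-C_1h^\theta\}$. Strict separation then gives $s,t\ge0$ with $sX-tY>C_1h^\theta t$ on the whole set. This contradicts (SM6). ∎

## SM5 Proofs of Section 2: Main result

*Proof of Theorem 1(i).* Suppose that $\sup(u-v)>0$. Choose a smooth $\psi$ with values in $[0,1]$ that vanishes near $\overline\Omega$ and equals $1$ outside a large ball. Then $L_k\psi$ has a positive lower bound on $\Omega$, uniformly over all the kernels. Replacing $u$ by $u$ plus a small multiple of $\psi-1$, we may assume that
$$
Iu\ge\eta>0\ \text{ in }\Omega,\qquad s_0:=\sup(u-v)>0,
$$
while $u\le g$ outside $\Omega$ still holds.

For $K\ge1$ and $K\delta^\kappa\le s_0/2$, consider
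$$
\Psi(x,y)=u(x)-v(y)-K\Phi(x-y).
$$
Its supremum is at least $s_0/2$. Every pair with $\Psi\ge s_0/4$ satisfies $|x-y|\le CK^{-1/\kappa}$, with $C$ independent of $K$ and $\delta$.

For large $K$, these pairs lie in a compact subset of $\Omega\times\Omega$. Indeed, uniform continuity of $g$ excludes that both points lie outside $\Omega$. Semicontinuity, together with $u\le v$ on $\partial\Omega$, excludes that they approach $\partial\Omega$ as $K\to\infty$. Thus $\Psi$ attains its maximum at some $(x,y)\in\Omega\times\Omega$.

Put $d=x-y$, $h=|d|$ and $p=K\nabla\Phi(d)$. Define
$$
\xi^1(z)=u(x+z)-u(x)-p\cdot z,\qquad\xi^2(z)=v(y+z)-v(y)-p\cdot z .
$$
Both functions vanish at the origin, and maximality gives
$$
\xi^1(z)-\xi^2(z')\le K\Theta(z-z').
$$
Lemma SM1 applies to $u$ at $x$ and to $v$ at $y$. Subtract the two resulting inequalities. For each pair of indices, apply (1) with the coupling of Proposition 2. Writing $\varpi$ for a bounded modulus of continuity of the $F_{\alpha\alpha'}$, we get
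$$
\eta\le KC_0\,r^{\kappa-\sigma(1-\theta)}-KC_0^{-1}h^{\kappa-\sigma}\mathbf 1_{\{h\ge C_0\delta\}}+\varpi(h).
$$

If $h\ge C_0\delta$, then $r\le2h$. The right-hand side is then negative once $h$ is small enough, and a sufficiently large $K$ guarantees this. Fix such a $K$. It follows that $h<C_0\delta$ for all small $\delta$. Letting $\delta\to0$ gives $\eta\le0$, a contradiction. ∎

*Proof of Theorem 1(ii).* Fix $\varepsilon$ small enough for all the preceding results, and consider the operator (6).

If $\langle k,\xi_\alpha\rangle\ge0$, then $t_{\alpha k}\equiv0$. Otherwise,
$$
t_{\alpha k}(x)=\frac{\big(-C_1|x-y_\alpha|^\theta-\langle k,\xi_\alpha\rangle\big)_+}{\langle k_\alpha^+,\xi_\alpha\rangle-\langle k,\xi_\alpha\rangle}.
$$
The denominator is at least $1$, so $|t_{\alpha k}(x)-t_{\alpha k}(x')|\le C_1|x-x'|^\theta$. Every $k_{\alpha k}(x,\cdot)$ belongs to $\mathcal K$. Hence $I$ is a pure Isaacs operator of class $\theta$.

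Let $x\in P\setminus S$, $b\in[0,1/16]$ and $\alpha=(x,b)$. The function $u_b$ is bounded and is smooth near $x$. For every index $\tilde\alpha$ and every $k\in\mathcal K$,
$$
L_{k_{\tilde\alpha k}}u_b(x)=\tfrac12\|\Delta_xu_b\|\,\langle k_{\tilde\alpha k}(x,\cdot),\xi_\alpha\rangle .
$$
For $\tilde\alpha=\alpha$, this is nonnegative for every $k$, by (5). Thus $Iu_b(x)\ge0$.

For an arbitrary $\tilde\alpha$, take the kernel $k$ of Proposition 6(b). It satisfies $t_{\tilde\alpha k}(x)=0$ and $\langle k,\xi_\alpha\rangle\le0$. Thus $Iu_b(x)\le0$.

So $Iu_b=0$ classically on $P\setminus S$, and the viscosity inequalities hold there by monotonicity. On $S$ there are no test functions, by Proposition 4. Every $u_b$ is therefore a viscosity solution in $P$.

These functions belong to $C_c^1(\mathbb R^n)$ by Lemma SM2(b). They all equal $U$ outside $P$, and they are distinct because $V(0)\ne0$. A dilation maps $P$ to $B_1$ and preserves the class of pure Isaacs operators of class $\theta$. ∎

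## References

Barles, G., E. Chasseigne, and C. Imbert (2011). Hölder continuity of solutions of second-order non-linear elliptic integro-differential equations. *J. Eur. Math. Soc.* 13, 1–26.

Barles, G. and C. Imbert (2008). Second-order elliptic integro-differential equations: viscosity solutions' theory revisited. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 25, 567–585.

Caffarelli, L. and L. Silvestre (2009). Regularity theory for fully nonlinear integro-differential equations. *Comm. Pure Appl. Math.* 62, 597–638.

Catalano, M., H. Lavenant, A. Lijoi, and I. Prünster (2021). A Wasserstein index of dependence for random measures. arXiv:2109.06646.

Figalli, A. and N. Gigli (2010). A new transportation distance between non-negative measures, with applications to gradients flows with Dirichlet boundary conditions. *J. Math. Pures Appl.* 94, 107–130.

Guillen, N., C. Mou, and A. Święch (2019). Coupling Lévy measures and comparison principles for viscosity solutions. *Trans. Amer. Math. Soc.* 372, 7327–7370.

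Ishii, H. and P.-L. Lions (1990). Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. *J. Differential Equations* 83, 26–78.

Jakobsen, E. R. and K. H. Karlsen (2006). A "maximum principle for semicontinuous functions" applicable to integro-partial differential equations. *NoDEA* 13, 137–165.

Mou, C. (2017). Perron's method for nonlocal fully nonlinear equations. *Anal. PDE* 10, 1227–1254.

Mou, C. and A. Święch (2015). Uniqueness of viscosity solutions for a class of integro-differential equations. *NoDEA* 22, 1851–1882.

Nadirashvili, N. (1997). Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. *Ann. Scuola Norm. Sup. Pisa Cl. Sci.* 24, 537–549.

Nadirashvili, N. and S. Vlăduţ (2008). Singular viscosity solutions to fully nonlinear elliptic equations. *J. Math. Pures Appl.* 89, 107–113.

Nonlocal Equations Wiki. Open problems: the entry on comparison for $x$-dependent nonlocal equations not in Lévy–Itô form. University of Texas at Austin.

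Serra, J. (2015). $C^{\sigma+\alpha}$ regularity for concave nonlocal fully nonlinear elliptic equations with rough kernels. *Calc. Var. Partial Differential Equations* 54, 3571–3601.
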